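# Line-tied magnetic fields relax without current sheets: Parker's hypothesis and the nonlinear energy principle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parker proposed in 1972 that a slightly perturbed magnetic equilibrium, anchored at conducting walls, will in general relax to a state with current sheets. We disprove this for viscous, perfectly conducting, incompressible MHD in three dimensions. Near any smooth line-tied equilibrium that is strictly stable according to the energy principle, every small smooth perturbation generates a global solution. The solution converges to a $C^\infty$ equilibrium with the topology of the perturbed field, and the current converges uniformly. No symmetry or topological condition is imposed. If the second variation of energy takes a negative value, the equilibrium is nonlinearly unstable.

## 1. Introduction

Let $\Omega$ be a bounded connected open set with smooth boundary in $\mathbb R^3$ or $\mathbb T^2\times\mathbb R$. Smooth always means smooth up to the boundary. For $\nu>0$ and a constant gravity vector $G$, consider

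$$
\begin{aligned}
&\rho(\partial_tu+u\cdot\nabla u)-\nu\Delta u+\nabla\Pi=B\cdot\nabla B+\rho G,\\
&\partial_t\rho+u\cdot\nabla\rho=0,\qquad \partial_tB=\operatorname{curl}(u\times B),\\
&\operatorname{div}u=\operatorname{div}B=0,\qquad u|_{\partial\Omega}=0 .
\end{aligned}\tag{1}
$$

Here $\Pi$ is the total pressure. The case $\rho\equiv1$, $G=0$ is the standard model of magnetic relaxation [M]. A *strong solution* has, on bounded time intervals, $\rho,B\in L^\infty_tW^{1,\infty}$, $\inf\rho>0$, $u\in L^2_t(H^2\cap W^{1,\infty})$ and $\partial_tu\in L^2_tL^2$.

The review [PH] states Parker's hypothesis [P] as follows:

> "if an equilibrium magnetic field is subjected to an arbitrary, small perturbation, then—under ideal plasma dynamics—the resulting magnetic field will in general not relax towards a smooth equilibrium, but rather, towards a state containing tangential magnetic field discontinuities."

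The original setting is a uniform field between two plates. The hypothesis has remained under debate [PH, L, EP].

### Results

A smooth divergence-free field is *line-tied* if it is transversal to $\partial\Omega$ and every field line reaches $\partial\Omega$ in both directions. A *rearrangement* is a smooth volume-preserving diffeomorphism $\phi$ of $\overline\Omega$ that fixes $\partial\Omega$ pointwise. It acts on fields by $\phi_*B=(\nabla\phi\,B)\circ\phi^{-1}$.

Let $(\bar\rho,\bar B,\bar\Pi)$ be a smooth equilibrium, so that $\bar B\cdot\nabla\bar B+\bar\rho G=\nabla\bar\Pi$, with $\bar\rho>0$ and $\bar B$ line-tied. Let $\mathcal V=\{\xi\in H^1_0:\operatorname{div}\xi=0\}$, and write $\|\cdot\|$ for the $L^2$ norm.

A displacement $\xi\in\mathcal V$ produces the variations $b=\operatorname{curl}(\xi\times\bar B)$ and $\sigma=-\xi\cdot\nabla\bar\rho$. Applying $\xi\cdot\nabla$ to the equilibrium equation gives

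$$
\bar B\cdot\nabla b+b\cdot\nabla\bar B+\sigma G=(\bar B\cdot\nabla)^2\xi-\nabla^2\bar\Pi\,\xi. \tag{2}
$$

The linear energy principle [BFKK] therefore concerns

$$
\delta W(\xi)=\int_\Omega|\bar B\cdot\nabla\xi|^2+\nabla^2\bar\Pi(\xi,\xi),\qquad
\gamma=\inf_{\xi\in\mathcal V,\ \|\xi\|=1}\delta W(\xi).
$$

We call the equilibrium *strictly stable* if $\gamma>0$.

**Theorem 1.** Suppose $\gamma>0$, and let $N\ge2$ be an integer. There are $k$ and $\varepsilon_0>0$ with the following property. Let $(\rho_0,u_0,B_0)$ be smooth, with $\operatorname{div}u_0=\operatorname{div}B_0=0$, $u_0|_{\partial\Omega}=0$ and
$$\|(\rho_0-\bar\rho,\;u_0,\;B_0-\bar B)\|_{C^k}<\varepsilon_0 .$$

(a) There is a rearrangement $\phi$ such that $\rho_\infty=\rho_0\circ\phi^{-1}$ and $B_\infty=\phi_*B_0$ form a $C^\infty$, strictly stable, line-tied equilibrium. It is the only rearrangement in a fixed $C^4$ neighbourhood of the identity that gives an equilibrium.

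(b) System (1) has a unique global strong solution with these data, and
$$
\|B(t)-B_\infty\|_{W^{1,\infty}}+\|\rho(t)-\rho_\infty\|_{W^{1,\infty}}+\|u(t)\|_{H^1}\le c_0(1+t)^{-N}.
$$

(c) As the data tend to $(\bar\rho,0,\bar B)$ in $C^\infty$, we have $\phi\to\mathrm{id}$ in $C^\infty$ and $c_0\to0$.

**Theorem 2.** Suppose $\gamma<0$. There are $\delta>0$ and smooth data tending to $(\bar\rho,0,\bar B)$ in $C^\infty$ for which no global strong solution satisfies $\sup_t\|u(t)\|<\delta$.

**Corollary 3 (Parker's two-plate problem).** Let $\Omega=\mathbb T^2\times(0,1)$, $\rho\equiv1$ and $G=0$. Every smooth divergence-free field close enough to $e_3$ relaxes from rest to a smooth equilibrium with the same footpoint map, and $\operatorname{curl}B(t)$ converges in $L^\infty$. Moreover, the fields that can be rearranged into a smooth, strictly stable, line-tied equilibrium form a nonempty $C^\infty$-open set of divergence-free fields.

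*Proof.* For $\bar B=e_3$ we have $\delta W=\|\partial_3\xi\|^2\ge\pi^2\|\xi\|^2$, so Theorem 1 applies. If $\psi_*B$ is a strictly stable equilibrium and $B'$ is near $B$, apply Theorem 1(a) to $\psi_*B'$. ∎

The equilibrium in Theorem 1 can be far from constant. Here are three further classes of examples.

- **Large shear.** In the slab with $G=0$, take $\bar B=(0,h(x_1),1)$ for any smooth periodic $h$. Then $\bar\Pi$ is constant, and Poincaré's inequality along field lines gives $\gamma\ge\pi^2$.
- **Current-free fields in curved domains.** If $\operatorname{curl}\bar B=0$ and $G=0$, integration by parts gives $\delta W=\|\bar B\cdot\nabla\xi-\xi\cdot\nabla\bar B\|^2$. Gronwall's inequality along field lines then gives $\gamma>0$. An example is $x/|x|^3$ in a spherical shell.
- **Rayleigh–Taylor.** In the slab take $\bar B=\beta e_3$ and $G=-g_0e_3$ with $g_0>0$, and let $\bar\rho(x_3)$ have $\bar\rho'>0$ somewhere. Put $\beta_c^2=\sup_{\psi\in H_0^1}g_0\int\bar\rho'\psi^2/\int\psi'^2$. Then $\gamma>0$ for $|\beta|>\beta_c$. For $0<|\beta|<\beta_c$, the test fields $(-l^{-1}\psi'\sin lx_1,\,0,\,\psi\cos lx_1)$, with suitable $\psi\in C_c^\infty$ and $l$ large, give $\gamma<0$.

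### Previous results and what is new

*Constant fields.* Global stability in the whole space is proved in [LXZ, AZ]. Tan and Wang [TW] treat a vertical field in a slab, and Wang [W2] treats the two-fluid Rayleigh–Taylor problem. These two papers require $B_0$ to be obtained from the constant field by a map fixing the walls. This excludes every nontrivial footpoint map, which is the case Parker asked about. Curved boundaries are raised as an open problem in [TW].

*Nonconstant fields.* Cai, Han and Zhao [CHZ] prove stability of two-dimensional shear fields. Ciampa and Lucà [CL] construct special infinite-dimensional families of solutions converging to a given small equilibrium on $\mathbb T^3$, and they note that stability remains open there. Modified relaxation equations are studied in [BFV, CP].

*Statics.* Perturbation expansions [vB, ZL] indicate that smooth equilibria exist near the uniform field. Buffoni and Wahlén [BW] construct such equilibria rigorously by Nash–Moser iteration, prescribing the footpoints and the Bernoulli function. Their result is static, is restricted to nearly constant fields, and gives finite regularity. For fields tangent to the boundary of a solid torus, Enciso and Peralta-Salas [EP] prove locally generic non-existence of smooth equilibria.

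To my knowledge, Theorem 1 is the first proof that an open set of three-dimensional data, with no restriction on topology, relaxes under (1) to nonconstant equilibria. It also appears to be the first proof that the energy principle implies nonlinear stability for general line-tied equilibria. Theorem 2 uses known methods and shows that the criterion is sharp apart from the case $\gamma=0$.

I make no claim about large perturbations, or about the pressureless compressible model of [L]. The limits obtained here need not be force-free.

### Method

The starting point is Wang's idea in [W1]. In Lagrangian coordinates the magnetic field can be eliminated, and the magnetic tension becomes $(\bar B\cdot\nabla)^2\eta$, where $\eta$ is the flow map. Between two walls this operator is coercive, which produces a variational stability threshold. In [W1] the field $\bar B$ is constant and the analysis is linear.

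We apply this elimination twice with nonconstant fields. Using $B_0$ as the reference field builds its topology into the operator and lets us find $B_\infty$. Using $B_\infty$ as the reference field then gives decay.

The operator is coercive only along field lines, so the static problem appears to lose a derivative. Lemma 9 shows that the loss is a gradient, which the pressure absorbs. A similar cancellation is used in [EM]. We also use elliptic regularization as in [KN] and two tiers of norms as in [GT2, TW].

## 2. Preliminaries

We use three classical facts [T, Chapter I and Appendix I].

**(F1)** Let $l\ge0$, $f\in H^l$ and $g\in H^{l+1}$ with $\int g=0$. The problem $-\Delta w+\nabla p=f$, $\operatorname{div}w=g$, $w|_{\partial\Omega}=0$ has a unique solution $(w,\nabla p)$, and $\|w\|_{H^{l+2}}+\|\nabla p\|_{H^l}\lesssim\|f\|_{H^l}+\|g\|_{H^{l+1}}$. When $f=0$ we write $w=\mathcal Sg$.

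**(F2)** An element of $H^{-1}$ that vanishes on $\mathcal V$ is a gradient. If $\nabla p\in H^{-1}$, then $p\in L^2$, and $\|p\|\lesssim\|\nabla p\|_{H^{-1}}$ when $\int p=0$.

**(F3)** If $h$ is smooth, divergence-free and tangent to $\partial\Omega$, then $\|h\|_{H^3}\lesssim\|\operatorname{curl}h\|_{H^2}+\|h\|$.

Pressure perturbations $q$ always have mean zero.

### Field-line coordinates

Let $B$ be line-tied. Let $\Sigma$ be the closed surface through which it enters $\Omega$, and let $T(y)$ be the exit time of the line starting at $y\in\Sigma$. By transversality, $T$ is smooth. Flowing from $y$ for time $zT(y)$ identifies $\Sigma\times[0,1]$ with $\overline\Omega$. In these coordinates
$$X:=B\cdot\nabla=T(y)^{-1}\partial_z,\qquad dx=\omega\,dz,$$
where $\omega$ is $T$ times the flux form of $B$ on $\Sigma$. Being line-tied is an open condition, and the coordinates depend continuously on $B$ in $C^\infty$.

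Fix finitely many functions on $\Sigma$ whose differentials span each cotangent space. Let $Z_i$ be their $\omega$-Hamiltonian vector fields, extended independently of $z$. They are divergence-free, commute with $\partial_z$, and span the tangent spaces of the level sets of $z$. Hence
$$\nabla=n\,\partial_z+\sum c_iZ_i,\qquad n=\nabla z\neq0,$$
with smooth vectors $c_i$. All these derivatives act on Cartesian components.

For words $Z^\alpha$ in the $Z_i$, define the space $H^{j,s}$ by
$$\|f\|_{j,s}^2=\sum_{|\alpha|\le s}\|Z^\alpha f\|_{H^j}^2\simeq\sum_{i\le j}\|\partial_z^if\|^2_{L^2(0,1;H^{s+j-i}(\Sigma))},$$
and put $H^{j,\infty}=\bigcap_sH^{j,s}$. These norms satisfy the usual interpolation inequality in $s$. We have $H^{1,s}\subset L^\infty(0,1;H^s(\Sigma))$, so $H^{1,2}\subset L^\infty$. The product inequality on $\Sigma$ gives
$$
\|ab\|_{j,s}\lesssim\|a\|_{1,s}\|b\|_{j,2}+\|a\|_{1,2}\|b\|_{j,s}\qquad(j=0,1,\ s\ge2). \tag{3}
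$$

The Lie derivatives of vector fields and of one-forms are
$$D_i\xi=Z_i\xi-(\nabla Z_i)\xi,\qquad \tilde D_if=Z_if+(\nabla Z_i)^Tf=-D_i^*f.$$
They preserve zero boundary values and satisfy
$$\operatorname{div}D_i\xi=Z_i\operatorname{div}\xi,\qquad \tilde D_i(a\nabla b)=(Z_ia)\nabla b+a\nabla Z_ib .$$
Both $D^\alpha$ and $\tilde D^\alpha$ equal $Z^\alpha$ plus shorter words with smooth matrix coefficients.

For a smooth symmetric matrix $H$, put
$$L=-X^2+H,\qquad e(\xi,w)=(X\xi,Xw)+(H\xi,w),\qquad\|\xi\|_X=\|\xi\|+\|\partial_z\xi\|.$$

**Lemma 4.** If $\gamma>0$, there is $c>0$ such that for all $(B,H)$ near $(\bar B,\nabla^2\bar\Pi)$ in $C^\infty$,
$$e(\xi,\xi)\ge c\|\xi\|_X^2\qquad(\xi\in\mathcal V).\tag{4}$$

*Proof.* At the equilibrium, combine $e(\xi,\xi)\ge\gamma\|\xi\|^2$ with $e(\xi,\xi)\ge\|X\xi\|^2-C\|\xi\|^2$.

For nearby $B$, let $\Theta$ send the point with $\bar B$-coordinates $(y,z)$ to the point with the same $B$-coordinates. Put $P=\nabla\Theta/\det\nabla\Theta$. The Piola transform $\xi'=P^{-1}\,\xi\circ\Theta$ lies in $\mathcal V$, and
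$$(X\xi)\circ\Theta=(\bar T/T)\,\bar X(P\xi').$$
As $(B,H)\to(\bar B,\nabla^2\bar\Pi)$, we have $\Theta\to\mathrm{id}$, $P\to I$ and $T\to\bar T$ smoothly. Therefore $e(\xi,\xi)=\delta W(\xi')+o(1)\|\xi'\|_{\bar X}^2$ and $\|\xi'\|_{\bar X}\simeq\|\xi\|_X$. ∎

**Uniformity.** It suffices to prove Theorem 1 for all late terms of an arbitrary sequence of data converging in $C^\infty$ to $(\bar\rho,0,\bar B)$. Indeed, counterexamples for $k=l$ and $\varepsilon_0=1/l$ would form such a sequence. Each constant below depends on finitely many derivatives of the coefficients and coordinates, and on positive lower bounds such as (4). The constants are therefore uniform along the sequence.

**Lemma 5.** If $\int g=0$, then $\|\mathcal Sg\|_{2,s}\lesssim\|g\|_{1,s}$. If $h\in H^{1,s}$ vanishes on $\partial\Omega$, then $\|\mathcal S\operatorname{div}h\|_{0,s}\lesssim\|h\|_{0,s}$. In particular, $\mathcal S\operatorname{div}$ extends boundedly to $H^{0,s}$.

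*Proof.* By density we may take smooth data. Let $w=\mathcal Sg$. Then $D^\alpha w$ solves the Stokes problem with divergence $Z^\alpha g$ and force $\sum_{|\beta|<|\alpha|}P_\beta Z^\beta w$, where the $P_\beta$ are differential operators of order at most two. The first bound follows from (F1) by induction.

Now let $g=\operatorname{div}h$. Solve $-\Delta\psi+\nabla p=D^\alpha w$ with $\psi\in\mathcal V\cap H^2$. Since $\psi$, $Z^\beta w$ and $D^\alpha h$ vanish on the boundary,
$$\|D^\alpha w\|^2=\sum_{|\beta|<|\alpha|}(Z^\beta w,P_\beta^*\psi)+(D^\alpha h,\nabla p).$$
The second bound follows from (F1) and induction. ∎

## 3. The resolvent

Assume (4), and let $\rho>0$ be smooth. For $\operatorname{Re}\lambda>0$ consider
$$\lambda^2\rho\xi-\lambda\nu\Delta\xi+L\xi+\nabla q=f,\qquad\xi\in\mathcal V.\tag{5}$$
Its sesquilinear form and the associated norm are
$$b_\lambda(\xi,w)=\lambda^2(\rho\xi,w)+\lambda\nu(\nabla\xi,\nabla w)+e(\xi,w),$$
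$$|\xi|_\lambda=|\lambda|\|\xi\|+|\lambda|^{1/2}\|\xi\|_{H^1}+\|\xi\|_X .$$
Let $|\cdot|^*_\lambda$ be the dual norm on $\mathcal V^*$, and write $\langle\lambda\rangle=1+|\lambda|$. Constants in this section do not depend on $\lambda$.

**Lemma 6.** Suppose $\tilde D^\alpha f\in H^{-1}$ for $|\alpha|\le s$. Then (5) has a unique solution, and
$$\sum_{|\alpha|\le s}|D^\alpha\xi|_\lambda\lesssim\sum_{|\alpha|\le s}|\tilde D^\alpha f|^*_\lambda .$$

*Proof.* Write $b_\lambda(\xi,\xi)=\lambda^2m+\lambda a+e$. Here $m,a,e\ge0$, and $m+e\lesssim a$ by Poincaré's inequality. Since $\operatorname{Re}(b_\lambda/\lambda)\ge a$, we have $|\lambda|a\le|b_\lambda|$.

If $|\lambda|\le1$, then $|\lambda|^2m\lesssim|\lambda|a$. If $|\lambda|\ge1$, then $e\lesssim|\lambda|a$. In either case the triangle inequality controls the remaining term. Thus $|b_\lambda(\xi,\xi)|\gtrsim|\xi|_\lambda^2$, and Lax–Milgram with (F2) gives the case $s=0$.

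Call a form *admissible* if it equals $\lambda^2b^{(0)}+\lambda b^{(1)}+b^{(2)}$, where the three terms are integrals of sesquilinear expressions with smooth coefficients in, respectively,
$$(\xi;w),\qquad(\xi,\nabla\xi;\,w,\nabla w),\qquad(\xi,\partial_z\xi;\,w,\partial_zw).$$
Such a form is bounded by $C|\xi|_\lambda|w|_\lambda$.

Let $U_h$ be the pullback of vector fields by the flow of $Z_i$. It preserves $\mathcal V$, and the flow preserves $dx$ and $\partial_z$. So if $b$ is admissible, then $b(U_h\cdot,U_h\cdot)$ is admissible with coefficients smooth in $h$. Its derivative $b'$ at $h=0$ is also admissible. It follows that
$$b_\lambda(U_h\xi-\xi,w)=\langle f,U_{-h}w-w\rangle+O(h)|\xi|_\lambda|w|_\lambda .$$
Taking $w=U_h\xi-\xi$ bounds the difference quotients. Hence $D_i\xi\in\mathcal V$ and $b_\lambda(D_i\xi,w)=\langle\tilde D_if,w\rangle+b_\lambda'(\xi,w)$. Repeating the argument gives
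$$b_\lambda(D^\alpha\xi,w)=\langle\tilde D^\alpha f,w\rangle+\sum_{|\beta|<|\alpha|}b^{\alpha\beta}(D^\beta\xi,w)$$
with admissible forms $b^{\alpha\beta}$. The estimate follows by induction. ∎

**Lemma 7.** Put $Q_s=\langle\lambda\rangle^2\|\xi\|_{0,s}+\langle\lambda\rangle\|\xi\|_{2,s}+\|\nabla q\|_{0,s}$. Then
$$Q_s\lesssim(1+|\lambda|^{-1})\|f\|_{0,s}\qquad\text{and}\qquad Q_s\lesssim\|f\|_{0,s+2}.$$

*Proof.* We have $|f|_\lambda^*\lesssim\langle\lambda\rangle^{-1}\|f\|$ and $|f|_\lambda^*\lesssim|\lambda|^{-1/2}\|f\|_{H^{-1}}$. Lemma 6 at orders $s$ and $s+1$ gives
$$
\langle\lambda\rangle^2\|\xi\|_{0,s}+\langle\lambda\rangle\|\partial_z\xi\|_{0,s}+|\lambda|\|\xi\|_{1,s+1}\lesssim\|f\|_{0,s}.\tag{6}
$$

Let $R=\|f\|_{0,s}+\langle\lambda\rangle\|\xi\|_{1,s+1}$. Apply $\tilde D^\alpha$ to (5) for $|\alpha|\le s+1$. By (6), $\|\nabla Z^\alpha q\|_{H^{-1}}\lesssim R$. So (F2) gives $\|q\|_{0,s+1}\lesssim R$.

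Equation (5) and the identity $\partial_z\operatorname{div}\xi=0$ now read
$$
-a_\lambda\partial_z^2\xi+n\,\partial_zq=R_1,\qquad n\cdot\partial_z^2\xi=R_2,\qquad a_\lambda=\lambda\nu|n|^2+T^{-2},\tag{7}
$$
where $\|R_1\|_{0,s}+\langle\lambda\rangle\|R_2\|_{0,s}\lesssim R$. The function $a_\lambda/\langle\lambda\rangle$ and its reciprocal are uniformly bounded, together with all their derivatives. Taking the scalar product of the first equation with $n$ determines $\partial_zq$, and the same equation then determines $\partial_z^2\xi$. Hence $Q_s\lesssim R$.

With (6) this proves the first bound, and also the second when $|\lambda|\ge1$. When $|\lambda|\le1$, the first two terms of (6) at order $s+2$ give $\|\xi\|_{1,s+1}\lesssim\|f\|_{0,s+2}$. ∎

## 4. The equilibrium with the topology of $B_0$

In this section we use the coordinates of $B_0$ and take $H=\nabla^2\bar\Pi$. Lemma 4 gives (4). For smooth functions define
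$$\|\xi\|_E=\|\xi\|_{H^3}+\|\partial_z\xi\|_{H^3},\qquad\|g\|_K=\|g\|_{H^2}+\|\partial_zg\|_{H^2},$$
$$\|f\|_F=\inf\{\|f_0\|_{H^3}+\|f_1\|_{H^3}:\ f=f_0+\partial_zf_1+\nabla p\},$$
where the infimum is over smooth $f_0,f_1,p$. Since $H^2$ is an algebra, $\|ab\|_K\lesssim\|a\|_K\|b\|_K$. Also $\|\nabla\xi\|_K\lesssim\|\xi\|_E$. For any smooth matrix $c$,
$$\|c\,\partial_z^i\xi\|_F\lesssim\|\xi\|_E\qquad(i=0,1,2).\tag{8}$$

**Lemma 8.** Let $f,g$ be smooth, with $g|_{\partial\Omega}=0$ and $\int g=0$. The problem
$$L\xi+\nabla q=f,\qquad\operatorname{div}\xi=g,\qquad\xi|_{\partial\Omega}=0$$
has a unique smooth solution, and $\|\xi\|_E\lesssim\|f\|_F+\|g\|_K$.

*Proof.* Uniqueness follows from (4).

*The case $g=0$.* Absorbing a gradient into $q$, we may assume $f=f_0+\partial_zf_1$. Then $|\tilde D^\alpha f|_\lambda^*\lesssim\|(f_0,f_1)\|_{0,|\alpha|}$. Let $\lambda\downarrow0$ in (5) and take a weak limit. The boundary condition persists because the trace is continuous for $\|\cdot\|_X$. By Lemma 6 and (F2), we obtain a solution satisfying
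$$\|(\xi,\partial_z\xi,q)\|_{0,s}\lesssim\|(f_0,f_1)\|_{0,s}\quad\text{for every }s.$$

Put $w=T^{-2}\partial_z\xi+f_1$. Then
$$\partial_z\xi=T^2(w-f_1),\qquad-\partial_zw+n\,\partial_zq=f_0-H\xi-\sum c_iZ_iq .$$
The identity $\partial_z\operatorname{div}\xi=0$ expresses $n\cdot\partial_zw$ linearly in terms of $\xi$, $w$, $Z_i\xi$, $Z_iw$, $f_1$ and $\nabla f_1$. Solving as in (7), we find that $Y=(\xi,w,q)$ satisfies a system with smooth coefficients,
$$\partial_zY=\sum A_iZ_iY+A_0Y+R,\qquad\|R\|_{H^{s-1}}\lesssim\|(f_0,f_1)\|_{H^s}.$$
Thus $\|Y\|_{j+1,s-j-1}\lesssim\|Y\|_{j,s-j}+\|R\|_{H^{s-1}}$ for $0\le j<s$. It follows that $\|Y\|_{H^s}\lesssim\|(f_0,f_1)\|_{H^s}$. This gives smoothness, and $s=3$ gives the estimate.

*General $g$.* Give $\Sigma$ the metric conformal to its induced metric whose area form is $\omega$. Solve
$$(\partial_z^2+\Delta_\Sigma)\psi=g,\qquad\psi|_{\partial\Omega}=0 .$$
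On the boundary, $\partial_z^2\psi=g-\Delta_\Sigma\psi=0$. So $\partial_z\psi$ solves the homogeneous Neumann problem with right side $\partial_zg$. Elliptic regularity gives $\|\psi\|_{H^4}+\|\partial_z\psi\|_{H^4}\lesssim\|g\|_K$.

The function $\partial_z^2\psi$ has mean zero. The field $\zeta=\nabla_\Sigma\psi+\mathcal S\partial_z^2\psi$ vanishes on the boundary, has divergence $g$, and satisfies $\|\zeta\|_E\lesssim\|g\|_K$. Subtract $\zeta$ from $\xi$ and use (8). ∎

In the next lemma $\nabla b$ is controlled only in $H^2$, yet the product is controlled in $H^3$ modulo gradients.

**Lemma 9.** For smooth scalar functions $a$ and $b$,
$$\|a\nabla b\|_F\lesssim\|a\|_{H^3}\|b\|_{H^3},\qquad\|(\partial_za)\nabla b\|_F\lesssim\|a\|_{H^3}\|b\|_E .$$

*Proof.* Take the Helmholtz decomposition $a\nabla b=h+\nabla p$. Since $\operatorname{curl}h=\nabla a\times\nabla b$, (F3) gives $\|h\|_{H^3}\lesssim\|a\|_{H^3}\|b\|_{H^3}$. This is the first bound.

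Now take the Lie derivative of the decomposition, as an identity of one-forms, along $\partial_z=TB_0\cdot\nabla$:
$$(\partial_za)\nabla b=-a\nabla\partial_zb+\partial_zh+(\nabla(TB_0))^Th+\nabla\partial_zp .$$
Applying the first bound to $a\nabla\partial_zb$ gives the second. ∎

### Proof of Theorem 1(a)

**Step 1: the equation.** Write $\phi=\mathrm{id}+\xi$. Then $B_\infty\circ\phi=X\phi$ and $(B_\infty\cdot\nabla B_\infty)\circ\phi=XB_0+X^2\xi$. Put
$$r_0=XB_0+\rho_0G-\nabla\bar\Pi,\qquad\Pi_\infty\circ\phi=\bar\Pi+\xi\cdot\nabla\bar\Pi+q .$$
Along our sequence of data, $r_0\to0$ in $C^\infty$. Compose the equilibrium equation with $\phi$ and multiply by $(\nabla\phi)^T$. Together with $\det\nabla\phi=1$, it becomes
$$
\begin{aligned}
L\xi+\nabla q&=f(\xi):=r_0+\sum_{i=1}^3\big(r_{0,i}+\partial_z(T^{-2}\partial_z\xi_i)\big)\nabla\xi_i,\\
\operatorname{div}\xi&=g(\xi):=1+\operatorname{div}\xi-\det(I+\nabla\xi),\qquad\xi|_{\partial\Omega}=0 .
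\end{aligned}\tag{9}
$$

The function $g(\xi)$ is a combination of minors of $\nabla\xi$ of orders two and three. Suppose $\xi|_{\partial\Omega}=0$. Then these minors have zero integral. They also vanish on the boundary, where $\nabla\xi$ has rank at most one. So Lemma 8 applies to the data $(f(\xi),g(\xi))$.

**Step 2: contraction.** If $\|\xi\|_E,\|\xi'\|_E\le\delta\le1$, Lemma 9 gives
$$\|f(\xi)-f(\xi')\|_F+\|g(\xi)-g(\xi')\|_K\lesssim(\delta+\|r_0\|_{H^3})\|\xi-\xi'\|_E .$$
With Lemma 8, this proves the uniqueness assertion.

Set $\xi^0=0$, and let $(\xi^{l+1},q^{l+1})$ be the smooth solution from Lemma 8 with data $(f(\xi^l),g(\xi^l))$. For small $r_0$, the iterates satisfy $\|\xi^l\|_E\lesssim\|r_0\|_{H^3}$ and are Cauchy in $E$. By the equation, $\nabla q^l$ converges in $H^2$. The limit solves (9), and $\|\xi\|_E+\|q\|_{H^3}\lesssim\|r_0\|_{H^3}$.

**Step 3: tangential regularity.** The field $D^\alpha\xi^{l+1}$ solves the problem of Lemma 8 with data
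$$\tilde D^\alpha f(\xi^l)+(LD^\alpha-\tilde D^\alpha L)\xi^{l+1}\qquad\text{and}\qquad Z^\alpha g(\xi^l).$$
The commutator is a sum of terms $c\,\partial_z^iZ^\beta\xi^{l+1}$ with $i\le2$ and $|\beta|<|\alpha|$, so (8) applies to it.

Expand the remaining terms by Leibniz's rule. This preserves the two forms in Lemma 9, because $Z_i$ commutes with $\partial_z$. The terms in which the whole word falls on one factor $\xi^l$ are exactly $f'(\xi^l)Z^\alpha\xi^l$ and $g'(\xi^l)Z^\alpha\xi^l$. All other terms involve only shorter words applied to $\xi^l$.

Assume inductively that $\sup_l\|Z^\beta\xi^l\|_E<\infty$ for $|\beta|<|\alpha|$. Then
$$\|Z^\alpha\xi^{l+1}\|_E\le C_0\|r_0\|_{H^3}\|Z^\alpha\xi^l\|_E+C_\alpha ,$$
where $C_0$ does not depend on $\alpha$. The single condition $C_0\|r_0\|_{H^3}\le\frac12$ therefore bounds every $\|Z^\alpha\xi\|_E$. Hence $\xi\in H^{4,\infty}$, and (9) gives $q\in H^{3,\infty}$.

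**Step 4: normal regularity.** Let $A=\operatorname{cof}(I+\nabla\xi)=(I+\nabla\xi)^{-T}$ and $m=An$. Then $|m|$ is bounded below. The first equation of (9) is equivalent to
$$-T^{-2}\partial_z^2\xi+m\,\partial_zq=r_0-A\Big(H\xi+\sum c_iZ_iq\Big).$$
Differentiating $\det(I+\nabla\xi)=1$ in $z$ gives
$$m\cdot\partial_z^2\xi=A:\ell\big(\nabla\xi,(\nabla Z_i\xi)_i\big),\tag{10}$$
where $\ell$ is linear with smooth coefficients.

Suppose $\xi\in H^{j+1,\infty}$ and $q\in H^{j,\infty}$ for some $j\ge3$. Then $m$, $|m|^{-2}$ and both right sides lie in the algebra $H^{j,\infty}$. Solving for $\partial_zq$ and $\partial_z^2\xi$ gives the same hypothesis with $j+1$ in place of $j$. So $\xi$ and $q$ are smooth.

All these bounds are uniform along the sequence of data. By interpolation, $(\xi,q)\to0$ in $C^\infty$. The extension of $\xi$ by zero has small Lipschitz constant, so $\phi$ is a diffeomorphism of $\overline\Omega$. Finally, $(\rho_\infty,B_\infty,\Pi_\infty)\to(\bar\rho,\bar B,\bar\Pi)$ in $C^\infty$, and Lemma 4 gives strict stability. This proves (a) and the first assertion of (c). ∎

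## 5. Relaxation

We now use the coordinates of $B_\infty$, with $X=B_\infty\cdot\nabla$ and $H=\nabla^2\Pi_\infty$. Again (4) holds uniformly.

We seek a flow map $\eta=\mathrm{id}+\xi$ with $\xi|_{\partial\Omega}=0$ and
$$\xi(0)=\xi_0:=\phi^{-1}-\mathrm{id},\qquad\xi_t(0)=v_0:=u_0\circ\phi^{-1}.$$
Define the Eulerian unknowns by
$$
\rho\circ\eta=\rho_\infty,\quad u\circ\eta=\xi_t,\quad B\circ\eta=B_\infty+X\xi,\quad\Pi\circ\eta=\Pi_\infty+\xi\cdot\nabla\Pi_\infty+q.\tag{11}
$$
If $\eta(t)$ is a volume-preserving diffeomorphism, these satisfy the initial conditions and every equation in (1) except possibly the momentum equation.

Let $A=\operatorname{cof}(I+\nabla\xi)$ and $\mathcal P=\rho_\infty\partial_t^2-\nu\Delta\partial_t+L$. Since $XB_\infty+\rho_\infty G=\nabla\Pi_\infty$, the momentum equation and the volume constraint become
$$\mathcal P\xi+\nabla q=\mathcal N(\xi,q),\qquad\operatorname{div}\xi=g(\xi),\tag{12}$$
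where
$$\mathcal N(\xi,q)=\nu\operatorname{div}\big((A^TA-I)\nabla\xi_t\big)-(A-I)(\nabla q+H\xi).$$
The first term of $\mathcal N$ is taken componentwise in $\xi_t$.

For $U=(\xi,q)$ with $\xi|_{\partial\Omega}=0$, put
$$[U]_s=\|\xi\|_{2,s}+\|\xi_t\|_{2,s}+\|\xi_{tt}\|_{0,s}+\|\nabla q\|_{0,s}.$$
Let $[U]_{s,j}$ be the $L^2$ norm of $[U]_s$ on $I_j=[j-1,j]$, for $j\ge1$. The standard trace inequalities in time, applied to $Z^\alpha\xi$, give
$$\sup_{I_j}\big(\|\xi\|_{2,s}+\|\xi_t\|_{1,s}\big)\lesssim[U]_{s,j}.\tag{13}$$

**Lemma 10.** Let $f\in L^2(0,\infty;H^{0,s})$. The problem $\mathcal P\zeta+\nabla q=f$, with $\zeta(t)\in\mathcal V$ and $\zeta(0)=\zeta_t(0)=0$, has a unique solution $U=(\zeta,q)$. It satisfies
$$[U]_{s,j}\lesssim j\,\|f\|_{L^2H^{0,s}}.\tag{14}$$
For each integer $M\ge0$ it also satisfies
$$\|(1+t)^M[U]_s\|_{L^2}\lesssim\|(1+t)^Mf\|_{L^2H^{0,s+2M+2}}.\tag{15}$$

*Proof.* Uniqueness follows by testing with $\zeta_t$.

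The Laplace transform of the problem is (5). Its solution is holomorphic in $\lambda$, and Lemma 7 bounds it on every half-plane $\operatorname{Re}\lambda\ge\tau>0$. The Paley–Wiener theorem gives a solution supported in $t\ge0$, with
$$\|e^{-\tau t}[U]_s\|_{L^2}\lesssim\min\big\{(1+\tau^{-1})\|f\|_{L^2H^{0,s}},\ \|f\|_{L^2H^{0,s+2}}\big\}.$$
Taking $\tau=1/j$ gives (14). Letting $\tau\to0$ gives (15) for $M=0$.

For $M\ge1$, the pair $t^MU$ solves the same problem with force
$$t^Mf+Mt^{M-1}(2\rho_\infty\zeta_t-\nu\Delta\zeta)+M(M-1)t^{M-2}\rho_\infty\zeta .$$
The case $M=0$ gives
$$\|t^M[U]_s\|_{L^2}\lesssim\|t^Mf\|_{L^2H^{0,s+2}}+\|(1+t)^{M-1}[U]_{s+2}\|_{L^2},$$
and (15) follows by induction. ∎

**Lemma 11.** Put $\mathcal Q(U)=(\mathcal Sg(\xi),0)$ and $\mathcal F(U)=\mathcal N(U)-\mathcal P\mathcal Sg(\xi)$. Both are finite sums of multilinear maps of degree at least two, evaluated on the diagonal. For $s\ge2$, each of these multilinear maps is bounded by
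$$C_s\sum_i[U_i]_{s,j}\prod_{l\ne i}[U_l]_{2,j}.$$
Here the terms of $\mathcal Q$ are measured in $[\,\cdot\,]_{s,j}$ and those of $\mathcal F$ in $L^2(I_j;H^{0,s})$.

*Proof.* The matrix $A-I$ is a polynomial in $\nabla\xi$ without constant term. By (13), $\nabla\xi$ is controlled in $L^\infty(I_j;H^{1,s})$. So (3) gives the stated bound for $\mathcal N$ in $L^2H^{0,s}$, and for $g(\xi)$ and $\partial_tg(\xi)$ in $L^2H^{1,s}$. Lemma 5 then controls $\mathcal Sg$ and $\partial_t\mathcal Sg$ in $L^2H^{2,s}$.

For the second time derivative, Piola's identity gives
$$\partial_tg(\xi)=\operatorname{div}h,\qquad h=(I-A^T)\xi_t,\qquad h|_{\partial\Omega}=0.\tag{16}$$
Hence $\partial_t^2\mathcal Sg=(\mathcal S\operatorname{div})h_t$, where $h_t=(I-A^T)\xi_{tt}-A_t^T\xi_t$. In the last product, place $A_t$ in $L^2H^{1,s}$ and $\xi_t$ in $L^\infty H^{0,s}$. Then (3) and Lemma 5 give the bound for $\mathcal Q$, and therefore for $\mathcal P\mathcal Sg$.

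The identities (16) and $\int g=0$ hold in each degree separately, so they also hold after polarization. ∎

### Proof of Theorem 1(b)

**Step 1: a global solution.** Let $M=N+1$ and $S=2+2(M+1)^2$. Define
$$|||U|||=\sup_{j\ge1}\big(j^M[U]_{2,j}+j^{-1}[U]_{S,j}\big),\qquad\varepsilon=\|(\xi_0,v_0)\|_{H^{S+2}} .$$
By Section 4, $\varepsilon\to0$ along the sequence of data. Interpolation between the orders $2$ and $S$, with weight $1/(M+1)$ on $S$, gives
$$[U]_{2M+4,j}\lesssim j^{1-M}|||U|||=j^{-N}|||U|||.\tag{17}$$

Work in the closed affine space of those $U$ with $|||U|||<\infty$, $\xi(0)=\xi_0$ and $\xi_t(0)=v_0$. Define $\mathcal T(U)=\mathcal Q(U)+(\zeta,q')$, where $\zeta(t)\in\mathcal V$ and
$$\mathcal P\zeta+\nabla q'=\mathcal F(U),\qquad\zeta(0)=\xi_0-\mathcal S\operatorname{div}\xi_0,\qquad\zeta_t(0)=v_0-\mathcal S\operatorname{div}v_0 .$$
To reduce this problem to Lemma 10, subtract $\chi(t)(\zeta(0)+t\zeta_t(0))$, where $\chi$ is a cutoff equal to one near $t=0$. This contributes $O(\varepsilon)$ to all the norms.

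The map $\mathcal T$ preserves the initial conditions. Indeed, $g(\xi_0)=\operatorname{div}\xi_0$. Also $\operatorname{div}(A(0)^Tv_0)=(\operatorname{div}u_0)\circ\phi^{-1}=0$, so (16) gives $\partial_t\mathcal Sg|_{t=0}=\mathcal S\operatorname{div}v_0$.

For $|||U|||\le1$, Lemma 11 and (17) give
$$
\begin{aligned}
\|\mathcal F(U)\|_{L^2(I_j;H^{0,S})}+[\mathcal Q(U)]_{S,j}&\lesssim j^{-N}|||U|||^2,\\
j^M\big(\|\mathcal F(U)\|_{L^2(I_j;H^{0,2M+4})}+[\mathcal Q(U)]_{2,j}\big)&\lesssim j^{-N}|||U|||^2 .
\end{aligned}
$$
The right sides are square summable in $j$. Use (14) with $s=S$ and (15) with $s=2$. This gives
$$|||\mathcal TU|||\le C\varepsilon+C|||U|||^2 .$$
The multilinear bounds give in the same way
$$|||\mathcal TU-\mathcal TU'|||\le C\big(|||U|||+|||U'|||\big)\,|||U-U'|||.$$

So $\mathcal T$ is a contraction on a ball of radius $C'\varepsilon$. This ball is nonempty, since it contains $(\chi(t)(\xi_0+tv_0),0)$. The fixed point solves (12). By (17),
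$$[U]_{4,j}\lesssim\varepsilon j^{-N}.\tag{18}$$
In particular $\|\nabla\xi(t)\|_{L^\infty}\lesssim\varepsilon$, so $\eta(t)$ is a volume-preserving $C^1$ diffeomorphism.

**Step 2: the pointwise bound on the current.** Put $v=\xi_t$, $w=\partial_z^2\xi$, $m=An$ and $r(t)=[U]_4(t)$. Since $H^{1,2}\subset L^\infty$, estimates (13) and (18) give
$$\|(\xi,\nabla\xi,\nabla Z_i\xi,v)(t)\|_{L^\infty}+\|v(t)\|_{H^1}\lesssim\varepsilon(1+t)^{-N}.\tag{19}$$
It remains to bound $w$. By (10), the component $m\cdot w$ already obeys the bound in (19).

The quantities $\xi$, $v$, $\nabla v$, $\nabla Z_iv$, $Z_iq$ and $m_t$ are all $O(r)$ pointwise. Also $\nabla A=O(1+|w|)$. So (12) takes the form
$$\nu|m|^2w_t+T^{-2}w-\rho_\infty v_t-m\,\partial_zq=O(r)(1+|w|).$$

Let $P$ be the orthogonal projection onto $m^\perp$, and put $W=P(\nu|m|^2w-\rho_\infty v)$. Then $|w|\lesssim|W|+\varepsilon(1+t)^{-N}$. Applying $P$ removes the pressure term, and $P_t=O(r)$. Therefore
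$$W_t+\frac{W}{\nu T^2|m|^2}=O(r)(1+|W|).$$

Since $W\in H^1(I_j;L^2)$ for every $j$, this is an ordinary differential equation for almost every $x$. Its damping coefficient is bounded below. Moreover $|W(0)|\lesssim\varepsilon$ and $\int_{I_j}r\lesssim\varepsilon j^{-N}$, which is summable. Gronwall's inequality gives
$$|W(t)|\lesssim\varepsilon e^{-ct}+\int_0^te^{-c(t-t')}r(t')\,dt'\lesssim\varepsilon(1+t)^{-N}.$$

Hence $\|\xi(t)\|_{W^{2,\infty}}\lesssim\varepsilon(1+t)^{-N}$. The formulas (11) now define a global strong solution, and it satisfies (b) with $c_0=C\varepsilon$. This also completes (c).

**Step 3: uniqueness.** Let $(\rho,u,B)$ and $(\rho',u',B')$ be strong solutions with the same data, and let $(\sigma,w,b)$ be their difference. Put
$$\mathcal E=\int\sigma^2+\rho|w|^2+|b|^2,\qquad a'=\partial_tu'+u'\cdot\nabla u'-G .$$
The terms $(B\cdot\nabla b,w)$ and $(B\cdot\nabla w,b)$ cancel, because $w$ vanishes on the boundary. Therefore
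$$
\tfrac12\mathcal E'+\nu\|\nabla w\|^2\le C\|\nabla(\rho',u',B')\|_{L^\infty}\,\mathcal E+\int|\sigma||a'||w|.\tag{20}
$$
The last integral is at most $\frac\nu4\|\nabla w\|^2+C\|a'\|^2\|\sigma\|_{L^3}^2$. The equation $\sigma_t+u\cdot\nabla\sigma=-w\cdot\nabla\rho'$ gives
$$\tfrac d{dt}\|\sigma\|_{L^3}^2\le\tfrac\nu4\|\nabla w\|^2+C\|\sigma\|_{L^3}^2 .$$
Adding the two inequalities and applying Gronwall's inequality shows that the difference vanishes. ∎

## 6. Proof of Theorem 2

We combine the variational construction of growing modes in [GT1, W1] with Grenier's method [G]. All coefficients are those of $(\bar\rho,\bar B,\bar\Pi)$.

**A growing mode.** For real $\lambda>0$, let $\mu(\lambda)$ be the infimum of $b_\lambda(\xi,\xi)$ over $\xi\in\mathcal V$ with $\|\xi\|=1$. By Rellich's theorem it is attained. Fix $C>\|H\|_{L^\infty}$. For $\lambda\le\lambda'$,
$$\mu(\lambda)+C\le\mu(\lambda')+C\le(\lambda'/\lambda)^2(\mu(\lambda)+C),$$
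so $\mu$ is continuous. It is negative for small $\lambda$ because $\gamma<0$, and it is positive for large $\lambda$.

Thus $\mu(\Lambda)=0$ for some $\Lambda>0$. A minimizer $\xi_1\ne0$ solves (5) with $\lambda=\Lambda$ and $f=0$. For $\lambda>\Lambda$ we have $b_\lambda(\xi,\xi)\ge(\lambda-\Lambda)\nu\|\nabla\xi\|^2$, so (5) is solvable for every smooth $f$.

All these solutions are smooth. To see this, add $C\xi$ to both sides of (5), so that (4) holds with $H+CI$ in place of $H$. Lemma 7 improves $\xi\in H^{0,s}$ to $\xi\in H^{2,s}\subset H^{0,s+2}$, which gives all tangential derivatives. Then (7) gives the normal derivatives.

**An approximate solution.** By (2), the triple
$$Y_1=\big(-\xi_1\cdot\nabla\bar\rho,\ \Lambda\xi_1,\ \operatorname{curl}(\xi_1\times\bar B)\big)$$
is a mode of the linearization of (1) with growth rate $\Lambda$. Put $\theta=\varepsilon e^{\Lambda t}$, and seek
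$$Y^a=(\bar\rho,0,\bar B)+\sum_{j=1}^J\theta^jY_j ,$$
with a similar expansion for the pressure.

For $j\ge2$, the coefficient of $\theta^j$ in (1) is the linearized system at $\lambda=j\Lambda$, with smooth sources determined by $Y_1,\dots,Y_{j-1}$. Write its velocity as $\lambda\xi$, and eliminate the density and the field. By (2), the system reduces to (5), so it has a smooth solution. Its magnetic component is a curl and is therefore divergence-free. Thus $Y^a$ satisfies the constraints and the boundary condition exactly, and it satisfies the evolution equations up to $O(\theta^{J+1})$.

**Comparison.** Suppose $Y=(\rho,u,B)$ is a global strong solution with $Y(0)=Y^a(0)$. Choose $\theta_J>0$ so that, for $\theta\le\theta_J$, the sum in $Y^a$ has $C^1_{t,x}$ norm at most $\frac12\min\bar\rho$. On this time interval, (20) with the residual included gives
$$\mathcal E'\le2C_1\mathcal E+C_J\theta^{J+1}\sqrt{\mathcal E},$$
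where $C_1$ does not depend on $J$ or $\varepsilon$.

Choose $J\ge1$ with $(J+1)\Lambda>C_1$. Then $\|Y-Y^a\|\lesssim\theta^{J+1}$, and hence
$$\|u(t)\|\ge\Lambda\theta-C\theta^2 .$$
Fix $\theta_0\in(0,\theta_J]$ with $C\theta_0\le\Lambda/2$. For every $\varepsilon<\theta_0$, at the time when $\theta=\theta_0$ we have $\|u\|\ge\delta:=\Lambda\theta_0/2$. The data $Y^a(0)$ tend to the equilibrium in $C^\infty$ as $\varepsilon\to0$. ∎

## References

- [AZ] H. Abidi, P. Zhang, On the global solution of a 3-D MHD system with initial data near equilibrium, *Comm. Pure Appl. Math.* 70 (2017).
- [BFKK] I. Bernstein, E. Frieman, M. Kruskal, R. Kulsrud, An energy principle for hydromagnetic stability problems, *Proc. Roy. Soc. A* 244 (1958).
- [BFV] R. Beekie, S. Friedlander, V. Vicol, On Moffatt's magnetic relaxation equations, *Comm. Math. Phys.* 390 (2022).
- [BW] B. Buffoni, E. Wahlén, Steady three-dimensional rotational flows: an approach via two stream functions and Nash–Moser iteration, *Anal. PDE* 12 (2019). See also arXiv:2505.01748.
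- [CHZ] Y. Cai, B. Han, N. Zhao, Global nonlinear stability of the 2D incompressible viscous non-resistive MHD under sheared magnetic field, arXiv:2606.29160.
- [CL] G. Ciampa, R. Lucà, Magnetic relaxation for the MHD equations via the stable manifold method, arXiv:2607.21328.
- [CP] P. Constantin, F. Pasqualotto, Magnetic relaxation of a Voigt–MHD system, *Comm. Math. Phys.* 402 (2023).
- [EM] D. Ebin, J. Marsden, Groups of diffeomorphisms and the motion of an incompressible fluid, *Ann. of Math.* 92 (1970).
- [EP] A. Enciso, D. Peralta-Salas, Obstructions to topological relaxation for generic magnetic fields, arXiv:2308.15383.
- [G] E. Grenier, On the nonlinear instability of Euler and Prandtl equations, *Comm. Pure Appl. Math.* 53 (2000).
- [GT1] Y. Guo, I. Tice, Linear Rayleigh–Taylor instability for viscous, compressible fluids, *SIAM J. Math. Anal.* 42 (2010).
- [GT2] Y. Guo, I. Tice, Almost exponential decay of periodic viscous surface waves without surface tension, *Arch. Ration. Mech. Anal.* 207 (2013).
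- [KN] J. Kohn, L. Nirenberg, Non-coercive boundary value problems, *Comm. Pure Appl. Math.* 18 (1965).
- [L] B. C. Low, Topological nature of the Parker magnetostatic theorem, *Phys. Plasmas* 30 (2023), 012903.
- [LXZ] F. Lin, L. Xu, P. Zhang, Global small solutions of 2-D incompressible MHD system, *J. Differential Equations* 259 (2015).
- [M] H. K. Moffatt, Magnetostatic equilibria and analogous Euler flows of arbitrarily complex topology, Part 1, *J. Fluid Mech.* 159 (1985).
- [P] E. N. Parker, Topological dissipation and the small-scale fields in turbulent gases, *Astrophys. J.* 174 (1972).
- [PH] D. Pontin, G. Hornig, The Parker problem: existence of smooth force-free fields and coronal heating, *Living Rev. Sol. Phys.* 17 (2020), 5.
- [T] R. Temam, *Navier–Stokes Equations: Theory and Numerical Analysis*, AMS Chelsea, 2001.
- [TW] Z. Tan, Y. Wang, Global well-posedness of an initial-boundary value problem for viscous non-resistive MHD systems, *SIAM J. Math. Anal.* 50 (2018).
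- [vB] A. van Ballegooijen, Electric currents in the solar corona and the existence of magnetostatic equilibrium, *Astrophys. J.* 298 (1985).
- [W1] Y. Wang, Critical magnetic number in the MHD Rayleigh–Taylor instability, arXiv (2010); *J. Math. Phys.* 53 (2012).
- [W2] Y. Wang, Sharp nonlinear stability criterion of viscous non-resistive MHD internal waves in 3D, *Arch. Ration. Mech. Anal.* 231 (2019).
- [ZL] E. Zweibel, H.-S. Li, The formation of current sheets in the solar atmosphere, *Astrophys. J.* 312 (1987).
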